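\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Int}{\operatorname{Int}}

\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Uniformly quasiregular maps]{Arithmeticity and topology of uniformly quasiregular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the generalized Lichnerowicz problem in every dimension. A closed oriented Riemannian manifold carries a uniformly quasiregular self-map of degree at least two if and only if it is a quasiregular quotient of Euclidean space by a crystallographic group, or its universal cover is a closed rational homology sphere. Outside the second case every such map is a Latt\`es map. This follows from an arithmeticity theorem for maps whose equilibrium measure is not singular. For existence we show that every simply connected rational homology sphere is the base of a branched covering by the sphere.
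\end{abstract}
\maketitle

\section*{Introduction}

Let $M$ be a closed connected oriented Riemannian manifold of dimension $n\ge2$ and volume one. A continuous map $f$ between oriented Riemannian $n$-manifolds is \emph{$K$-quasiregular} if it belongs to $W^{1,n}_{\rm loc}$ and $|Df|^n\le KJ_f$ almost everywhere, where $J_f$ is the Jacobian. We consider maps $f:M\to M$ such that
\begin{enumerate}
\item all iterates of $f$ are $K$-quasiregular with the same $K$;
\item the degree $d$ of $f$ is at least two.
\end{enumerate}
We call them \emph{uniformly quasiregular}, or \emph{uqr}. By \cite{IM} these are the non-invertible maps that are conformal for some bounded measurable conformal structure, so they generalize rational maps of the Riemann sphere.

The \emph{generalized Lichnerowicz problem} of Martin, Mayer and Peltonen \cite{MMP} asks which manifolds carry a uqr map. Examples exist on spheres \cite{IM}, on spherical space forms \cite{Pe}, and on quotients of tori \cite{M1,AKP}. Kangaslampi \cite{Kl} settled dimension three. In higher dimensions Kangasniemi proved that $\dim H^*(M;\R)\le 2^n$ \cite{K1} and that $(S^2\times S^2)\#(S^2\times S^2)$ carries no uqr map \cite{K2}. The main step of \cite{K1} is that the equilibrium measure of $f$ is absolutely continuous unless $M$ is a rational homology sphere.

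Here we give a complete answer. Recall that a \emph{crystallographic group} is a discrete cocompact group of isometries of $\R^n$. Call $M$ a \emph{Euclidean quotient} if there is a surjective quasiregular map $\psi:\R^n\to M$ whose fibers are the orbits of a crystallographic group $\Gamma$. The action need not be free; for instance $S^n$ and $S^2\times S^2$ are Euclidean quotients. A uqr map $f$ is a \emph{Latt\`es map} if, for some such $\psi$ and $\Gamma$,
\[
f\circ\psi=\psi\circ A,\qquad A\Gamma A^{-1}\subset\Gamma,
\]
where $A$ is a similarity of $\R^n$.

The results come in two parts. The first (Theorem~\ref{T1}) says that a uqr map with a non-singular equilibrium measure is a Latt\`es map. Its proof follows the scheme that Katok and Rodriguez Hertz \cite{KRH} introduced for higher rank abelian actions. An absolutely continuous invariant measure gives a measurable flat structure, this structure is developed by a map from $\R^n$, and the symmetry group of the developing map is shown to be crystallographic.

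The second part (Theorem~\ref{T2}) is the classification of manifolds. The first part reduces it to rational homology spheres. For these there turns out to be no further obstruction, because of a new existence theorem for branched coverings (Theorem~\ref{T3}).

\section{Formulation of results}

\subsection{The arithmeticity theorem}
The pull-back of a measure $\mu$ by $f$ is defined by
$\int\eta\,d(f^*\mu)=\int\sum_{f(x)=y}\eta(x)\,d\mu(y)$,
preimages being counted with their local indices. In particular $f^*(\rho\vol)=(\rho\circ f)J_f\vol$. Okuyama and Pankka \cite{OP} proved that the weak limit
\begin{equation}\label{equil}
\mu_f=\lim_{k\to\infty}d^{-k}J_{f^k}\vol
\end{equation}
exists, satisfies $f^*\mu_f=d\cdot\mu_f$, and has the Julia set of $f$ as its support. It is called the \emph{equilibrium measure}.

\begin{thm}\label{T1}
For a uqr map $f:M\to M$ of degree $d$ the following are equivalent:
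\begin{enumerate}
\item $\mu_f$ is not singular with respect to the volume;
\item there is a non-zero $\rho\in L^1(M)$, $\rho\ge0$, with $(\rho\circ f)J_f=d\cdot\rho$ almost everywhere;
\item $f$ is a Latt\`es map.
\end{enumerate}
\end{thm}

\begin{rem}
For rational maps this is due to Zdunik \cite{Z}; see also \cite{M2}, and \cite{BD} for holomorphic maps of projective spaces. For uqr maps of $S^n$, $n\ge3$, Martin and Mayer \cite{MM} obtained the Latt\`es property when the set of conical points has positive volume. Theorem~\ref{T1} needs no assumption on conical points.
\end{rem}

\subsection{A corollary from arithmeticity}

\begin{coro}\label{C1}
Suppose that the universal cover of $M$ is not a closed rational homology sphere. Then every uqr map of $M$ is a Latt\`es map. In particular its Julia set is all of $M$.
\end{coro}

\begin{proof}
Let $f$ be uqr. We first find a finite cover $p:M'\to M$ such that $f$ lifts to $M'$ and $M'$ is not a rational homology sphere. If $\pi_1(M)$ is finite, take the universal cover.

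Suppose that $\pi_1(M)$ is infinite. A manifold with a uqr map receives a non-constant quasiregular map from $\R^n$ \cite{Kl}. So $\pi_1(M)$ has polynomial growth \cite[Chapter X]{VSC}, and it has a nilpotent subgroup of some finite index $q$ \cite{G}. Let $H$ be the intersection of all subgroups of index at most $q$. It has finite index and is mapped into itself by every endomorphism of $\pi_1(M)$. It is infinite, finitely generated and nilpotent, so its abelianization is infinite. The cover corresponding to $H$ is as required.

The lift $f'$ is uqr of degree $d$. Kangasniemi's theorem \cite{K1} states that the equilibrium measure of a uqr map is absolutely continuous if the manifold is not a rational homology sphere. It applies to $f'$. Since $J_{f'^k}=J_{f^k}\circ p$, formula \eqref{equil} gives $\mu_f=p_*\mu_{f'}$. Hence $\mu_f$ is absolutely continuous, and $f$ is a Latt\`es map by Theorem~\ref{T1}. As $A$ expands, every non-empty open set is mapped onto $M$ by all large iterates of $f$.
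\end{proof}

\begin{rem}
Martin and Mayer \cite{MM} conjectured that for $n\ge3$ a Julia set of positive volume already forces the Latt\`es property. Corollary~\ref{C1} proves this statement for the manifolds to which it applies. We do not prove it for the sphere, where it was originally formulated.
\end{rem}

\subsection{The topology theorem}

\begin{thm}\label{T2}
A closed connected oriented Riemannian manifold $M$ of dimension $n\ge2$ carries a uqr map if and only if at least one of the following holds:
\begin{enumerate}
\item $M$ is a Euclidean quotient;
\item the universal cover of $M$ is a closed rational homology sphere.
\end{enumerate}
\end{thm}

Existence in case (2) rests on a piecewise linear (PL) statement. A \emph{PL branched covering} is a map of closed oriented PL $n$-manifolds which, for some triangulations, is simplicial, and is injective and orientation preserving on each $n$-simplex.

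\begin{thm}\label{T3}
Let $M$ be a closed simply connected PL manifold of dimension $n\ge4$ with the rational homology of $S^n$. Then there is a PL branched covering $S^n\to M$, where $S^n$ is the standard PL sphere.
\end{thm}

\subsection{Topological corollaries}
Condition (1) of Theorem~\ref{T2} is essentially topological.

\begin{coro}\label{C2}
For $n\ne4$, the manifold $M$ carries a uqr map if and only if it is homeomorphic to $\R^n/\Gamma$ for a crystallographic group $\Gamma$, or its universal cover is a closed rational homology sphere. For $n=4$ this condition holds if and only if $M$ carries a uqr map for some smooth structure.
\end{coro}

\begin{proof}
By Theorem~\ref{T2} it suffices to consider $M$ homeomorphic to $\R^n/\Gamma$ and to make it a Euclidean quotient. We use two theorems of Lange on finite groups $P\subset O(n)$. If $\R^n/P$ is a topological manifold, then $P$ is the product of a group generated by rotations about codimension two subspaces and of copies of the binary icosahedral subgroup of $SU(2)$, the factors acting in mutually orthogonal subspaces \cite{L2}. If $P$ is generated by such rotations, then $\R^n/P$ is a PL manifold \cite{L1}.

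An element of order five in a binary icosahedral factor has irrational trace, so it cannot preserve a lattice. Thus all point stabilizers in $\Gamma$ are generated by rotations, and $\R^n/\Gamma$ is a PL manifold. For $n\ne4$ it is bi-Lipschitz homeomorphic to $M$, by the uniqueness of Lipschitz structures \cite{S}. For $n=4$ it has a compatible smooth structure, as every PL four-manifold does. In both cases the quotient map, suitably oriented, is Lipschitz with Jacobian bounded below by a positive constant. So it is quasiregular.
\end{proof}

\begin{coro}\label{C3}
A closed simply connected four-manifold with a uqr map is homeomorphic to $S^4$, $\C P^2$ or $S^2\times S^2$. All three types occur.
\end{coro}

\begin{proof}
If $b_2(M)=0$, then $M$ is homeomorphic to $S^4$ by Freedman's classification \cite{F}. Otherwise $M=\R^4/\Gamma$ by Theorem~\ref{T2}. The space $H^2(M;\R)$ consists of the constant $2$-forms invariant under the group $P\subset SO(4)$ of linear parts of $\Gamma$. So $P$ fixes a non-zero self-dual or anti-self-dual form, and we may assume that $P\subset U(2)$.

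By Armstrong's theorem \cite{Ar}, a group acting properly discontinuously on a simply connected manifold with simply connected quotient is generated by elements with fixed points. Since $M$ is a manifold, the links $S^3/\Gamma_z$ are simply connected. Therefore the stabilizers $\Gamma_z$ are generated by complex reflections, and then so is $\Gamma$.

If $P$ is irreducible on $\C^2$, it has a one-dimensional space of invariant $(1,1)$-forms and no invariant $(2,0)$-form. Then $b_2(M)=1$, and the smooth manifold $M$ is homeomorphic to $\C P^2$ by \cite{F}. If $P$ is reducible, each reflection acts in one of two coordinates. Then $\Gamma=\Gamma_1\times\Gamma_2$ and $M=S^2\times S^2$.

For existence, write $S^2=\C/\Gamma_1$. Its square and its symmetric square $\C P^2$ are quotients of $\C^2$ by crystallographic groups, so Corollary~\ref{C2} applies to all three manifolds.
\end{proof}

A manifold is \emph{quasiregularly elliptic} if it receives a non-constant quasiregular map from $\R^n$. The simply connected four-manifolds with this weaker property are, up to homeomorphism, the smooth ones with $b_2^+,b_2^-\le3$ \cite{PZ,HP}. Thus most of them carry no uqr map. In the opposite direction, Theorem~\ref{T2} and \cite{Kl} give the following.

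\begin{coro}
Every closed simply connected smooth rational homology sphere is quasiregularly elliptic. This includes the Wu manifold $SU(3)/SO(3)$ and all smooth homotopy four-spheres.
\end{coro}

\subsection{Structure of the proof and its sources}
Sections~\ref{S2} and~\ref{S3} prove Theorem~\ref{T1}. In \cite{KRH} the developing map is assembled from affine parameters on invariant foliations. There are no foliations here, and we obtain it as a limit of rescaled iterates. Rescaling at points of approximate continuity of a conformal structure is the method of Tukia \cite{T}, used for uqr maps in \cite{MM}. There, convergence to a non-constant limit is assumed. Our observation is that the invariant density forces it. The estimate behind this is of the length--area type used in \cite{MR,BH}. The symmetry group in Section~\ref{S3} plays the role of the homoclinic group of \cite{KRH}.

Section~\ref{S4} proves Theorem~\ref{T3} and is independent of Sections~\ref{S2} and~\ref{S3}. We remove the folds of a map $S^n\to M$ at the cost of adding one-handles to the source, and then remove the handles by changing the branch set. The ingredients have classical ancestors: Hopf's cancellation of sheets of opposite signs, the Clebsch--L\"uroth argument with transpositions, and Montesinos' description of surgery by double coverings \cite{Mo}. For deformations of maps to branched coverings in dimension three see \cite{BE,E}.

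Section~\ref{S5} deduces Theorem~\ref{T2}.

\section{Flat structures and rescalings}\label{S2}

\subsection{The invariant metric}
We use the following facts about a non-constant quasiregular map $\psi$ of connected manifolds; see \cite{R}.
\begin{itemize}
\item It is discrete and open, with positive local indices. The \emph{branch set} $B_\psi$, where it is not locally injective, is closed, has volume zero, and has topological dimension at most $n-2$.
\item It is differentiable with $J_\psi>0$ almost everywhere. Images and preimages of null sets are null. The chain rule and the change of variables formula hold.
\item Its local inverses are quasiregular, with distortion bounded in terms of that of $\psi$.
\end{itemize}
Also, a locally uniform limit of $K$-quasiregular maps is $K$-quasiregular, possibly constant.

A uqr map $f$ preserves a bounded measurable conformal structure \cite{IM}. That is, there is a measurable Riemannian metric $G$, uniformly equivalent to the given one and with the same volume form, such that $f^*G=J_f^{2/n}G$. To obtain it, pull back the given metric by $f^k$ and normalize the volume. At almost every point this gives a bounded sequence in the non-positively curved space $SL(n,\R)/SO(n)$. Its asymptotic center is equivariant and does not change when the sequence is shifted, so it defines $G$.

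For the rest of this section assume condition (2) of Theorem~\ref{T1}, with $\int\rho=1$. Put
\[
\mu=\rho\vol,\qquad g=\rho^{2/n}G .
\]
The metric $g$ is allowed to vanish. Its volume measure is $\mu$, and
\begin{equation}\label{homothety}
f^*g=d^{2/n}g .
\end{equation}
Almost every point has $d$ preimages, so the change of variables formula shows that $\mu$ is $f$-invariant.

\subsection{Compactness}

\begin{lem}\label{energy}
Let $\sigma\ge0$ be a bounded measurable function on $M$ with $\int\sigma=1$. There is a constant $C=C(M,K,\sup\sigma)$ such that
\[
\int\zeta^nJ_\psi\le2\int\zeta^n(\sigma\circ\psi)J_\psi+C\int|\nabla\zeta|^n
\]
for every $K$-quasiregular map $\psi$ from a domain in $\R^n$ to $M$ and every Lipschitz function $\zeta\ge0$ with compact support in that domain.
\end{lem}

\begin{proof}
For a smooth $(n-1)$-form $\tau$ on $M$ we have $d\psi^*\tau=\psi^*d\tau$ weakly. Integration by parts, H\"older's inequality and $|D\psi|^n\le KJ_\psi$ give
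\begin{equation}\label{parts}
\Big|\int\zeta^n\psi^*d\tau\Big|\le C\sup_{\psi(\operatorname{supp}\zeta)}|\tau|\cdot\|\nabla\zeta\|_{L^n}\Big(\int\zeta^nJ_\psi\Big)^{\frac{n-1}n}.
\end{equation}
Suppose that $\sigma$ is smooth. Solving $\Delta u=1-\sigma$ and taking $\tau=\pm*du$, we get $d\tau=(1-\sigma)\vol$. By elliptic estimates $\sup|\tau|$ is bounded in terms of $M$ and $\sup\sigma$. The claim follows from \eqref{parts} and Young's inequality.

In general, approximate $\sigma$ almost everywhere by uniformly bounded smooth probability densities. Preimages of null sets are null, so dominated convergence applies.
\end{proof}

\begin{lem}\label{compact}
Let $\sigma$ be as above and let $\psi_k:B(0,R_k)\to M$, $R_k\to\infty$, be non-constant $K$-quasiregular maps. Assume that
\begin{enumerate}
\item the functions $(\sigma\circ\psi_k)J_{\psi_k}$ are bounded above by a sequence that converges in $L^1_{\rm loc}(\R^n)$;
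\item $\liminf\int_BJ_{\psi_k}>0$ for some ball $B$.
\end{enumerate}
Then a subsequence converges locally uniformly to a non-constant quasiregular map $\R^n\to M$.
\end{lem}

\begin{proof}
Fix $z\in\R^n$ and a small $\epsilon>0$. A point has zero $n$-capacity. So there are functions $0\le\zeta\le1$, with arbitrarily small support, that equal one near $z$ and satisfy $\int|\nabla\zeta|^n<\epsilon$. By (1) and Lemma~\ref{energy} there is $r>0$ such that
\[
\int_{B(z,r)}|D\psi_k|^n\le C\epsilon\qquad\text{for all large }k,
\]
where $C$ does not depend on $\epsilon$.

By the Sobolev embedding on $(n-1)$-spheres, there is $s=s(k)\in(r/2,r)$ such that $\psi_k(\partial B(z,s))$ lies in a closed ball $D\subset M$ of radius $C'\epsilon^{1/n}$. Since $\psi_k$ is open, the boundary of $\psi_k(B(z,s))$ lies in $D$. So $\psi_k(B(z,s))$ either lies in $D$ or contains the connected set $M\setminus D$. The second case is impossible, because this image has volume at most $C\epsilon$. Thus the sequence is equicontinuous at $z$, and a subsequence converges locally uniformly.

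Suppose that the limit is a constant $y$. Choose $\tau$ with $\tau(y)=0$ and $d\tau=\vol$ near $y$. Then \eqref{parts} gives $\int\zeta^nJ_{\psi_k}\to0$ for every $\zeta$, contrary to (2).
\end{proof}

\subsection{The developing map}
A \emph{developing map} is a non-constant quasiregular map $\psi:\R^n\to M$ such that $\psi^*g$ is the Euclidean metric almost everywhere.

\begin{prop}\label{develop}
There exists a developing map.
\end{prop}

\begin{proof}
\emph{Choice of centers.} Take an oriented chart of positive $\mu$-measure and identify it with an open subset of $\R^n$. There $g$ is a matrix function, and $\varrho=\sqrt{\det g}$ is the Lebesgue density of $\mu$. The theorems of Lusin, Lebesgue and Egorov give a compact set $F$ in the chart with $\mu(F)>0$ such that $g|_F$ is continuous and positive definite and
\begin{equation}\label{leb}
r^{-n}\int_{B(x,r)}\big(|\varrho-\varrho(x)|+\min\{1,|g-g(x)|\}\big)\longrightarrow0\qquad(r\to0)
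\end{equation}
uniformly for $x\in F$.

Choose $L$ so that $E=\{\rho\le L\}$ has $\mu(E)>1-\mu(F)/2$. By invariance, $\mu(F\cap f^{-k}E)\ge\mu(F)/2$ for every $k$. Put $r_k=d^{-k/n}$. The set $F$ is covered by $O(r_k^{-n})$ balls of radius $r_k$ with centers in $F$. Hence there are $c>0$ and $x_k\in F$ such that
\begin{equation}\label{centers}
\mu\big(B(x_k,r_k)\cap f^{-k}E\big)\ge c\,d^{-k}.
\end{equation}
Pass to a subsequence along which $x_k\to x\in F$.

\emph{Convergence.} Define $\psi_k(z)=f^k(x_k+r_kz)$. These maps are quasiregular with a common constant on balls that exhaust $\R^n$. By \eqref{homothety},
\[
g_k(z):=(\psi_k^*g)(z)=g(x_k+r_kz),\qquad
\varrho_k(z):=\rho(\psi_k(z))J_{\psi_k}(z)=\varrho(x_k+r_kz).
\]
By \eqref{leb}, $g_k\to g(x)$ locally in measure and $\varrho_k\to\varrho(x)$ in $L^1_{\rm loc}$. The bounded density $\sigma=\rho\mathbf 1_E/\mu(E)$ satisfies $(\sigma\circ\psi_k)J_{\psi_k}\le\varrho_k/\mu(E)$. By \eqref{centers},
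\[
L\int_{B(0,1)}J_{\psi_k}\ge\int_{B(0,1)\cap\psi_k^{-1}E}\varrho_k\ge c .
\]
By Lemma~\ref{compact} we may assume that $\psi_k$ converges locally uniformly to a non-constant quasiregular map $\psi$. After a linear change of the variable $z$, we may also assume that the limit of the $g_k$ is the Euclidean metric and that $\varrho_k\to1$.

\emph{The limit is isometric.} Let $z\notin B_\psi$. Take a closed ball $V$ centered at $z$ on which $\psi$ is injective, and an open ball $U\ni\psi(z)$ whose closure lies in $\psi(\Int V)$. For large $k$ the degree of $\psi_k|_V$ over $U$ is one. Local indices are positive, so $\psi_k|_V$ has an inverse $h_k:U\to V$. The maps $h_k$ converge uniformly to $h=(\psi|_V)^{-1}$. They have bounded distortion and $\int_UJ_{h_k}\le\vol(V)$, so they also converge weakly in $W^{1,n}(U)$.

Let $K_k$ be the ratio $|D\,\mathrm{id}|^n/J_{\rm id}$ for the identity map from $\psi_k^*G$ to the Euclidean metric. The functions $K_k$ are uniformly bounded. They tend to one in measure on $V$, because $g_k$ is a scalar multiple of $\psi_k^*G$. Denote by $|\cdot|_G$ the operator norm from $G$ to the Euclidean metric. Then $|Dh_k|_G^n=(K_k\circ h_k)J_{h_k}$. For a continuous function $\chi\ge0$ with compact support in $U$ we obtain
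\[
\int_U\chi|Dh_k|_G^n=\int_V(\chi\circ\psi_k)K_k\longrightarrow\int_V\chi\circ\psi=\int_U\chi J_h .
\]
The left side is a continuous convex functional of $Dh_k\in L^n$, so it is weakly lower semicontinuous. Hence $|Dh|_G^n\le J_h$ almost everywhere. This forces all singular values of $Dh$ with respect to $G$ to be equal. Moreover
\[
\int_U\chi\rho=\int_V(\chi\circ\psi_k)\varrho_k\longrightarrow\int_U\chi J_h,
\]
so $J_h=\rho$. Therefore $h$ pulls the Euclidean metric back to $\rho^{2/n}G=g$. Since $B_\psi$ is a null set, $\psi$ is a developing map.
\end{proof}

\section{The arithmetic structure}\label{S3}

\subsection{The quotient}
We keep assuming condition (2) of Theorem~\ref{T1}. Quasiregular maps have no unique continuation property in general, but developing maps do.

\begin{lem}\label{unique}
Let $\psi_1,\psi_2$ be developing maps, and suppose that $\psi_1(z_1)=\psi_2(z_2)$ with $z_i\notin B_{\psi_i}$. Then there is an isometry $\gamma$ of $\R^n$ such that $\gamma(z_1)=z_2$ and $\psi_1=\psi_2\circ\gamma$.
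\end{lem}

\begin{proof}
Compose $\psi_1$ with the local inverse of $\psi_2$ at $z_2$. The result is a quasiconformal homeomorphism near $z_1$ whose derivative is orthogonal almost everywhere. It and its inverse are locally $1$-Lipschitz, so near $z_1$ it agrees with an isometry $\gamma$ of $\R^n$.

The closed set $B_{\psi_1}\cup\gamma^{-1}B_{\psi_2}$ has dimension at most $n-2$, so its complement $\Omega$ is connected and dense. Let $Z\subset\Omega$ be the non-empty open set of points near which $\psi_1=\psi_2\circ\gamma$. If $z\in\Omega$ lies in the closure of $Z$, then $\psi_1(z)=\psi_2(\gamma z)$. The first paragraph, applied to $z$ and $\gamma z$, gives an isometry $\gamma'$. It agrees with $\gamma$ on the part of $Z$ near $z$, so $\gamma'=\gamma$ and $z\in Z$. Hence $Z=\Omega$, and the lemma follows by continuity.
\end{proof}

Fix a developing map $\psi$, and let $\Gamma$ be the group of all isometries $\gamma$ of $\R^n$ with $\psi\circ\gamma=\psi$.

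\begin{prop}\label{quotient}
The group $\Gamma$ is crystallographic, $\psi$ is surjective, and the fibers of $\psi$ are the orbits of $\Gamma$.
\end{prop}

\begin{proof}
The map $\psi$ is injective on some ball. So an element of $\Gamma$ close to the identity is the identity, and $\Gamma$ is discrete.

Suppose that $\psi(z)=\psi(z')$. Since $\psi$ is open and $\psi(B_\psi)$ is a null set, there are $z_i\to z$ and $z_i'\to z'$ outside $B_\psi$ with $\psi(z_i)=\psi(z_i')$. Lemma~\ref{unique} gives $\gamma_i\in\Gamma$ with $\gamma_iz_i=z_i'$. By discreteness some $\gamma$ occurs infinitely often among the $\gamma_i$, and then $\gamma z=z'$. Thus the fibers are orbits.

It follows that $\psi$ is injective on a measurable fundamental set $\Phi$ of $\Gamma$. Since $(\rho\circ\psi)J_\psi=1$, the volume of $\Phi$ equals $\mu(\psi(\Phi))\le1$. By Bieberbach's theory, a discrete group of Euclidean isometries of finite covolume is cocompact. So $\psi(\R^n)$ is compact. It is also open, hence equal to $M$.
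\end{proof}

\subsection{Proof of Theorem~\ref{T1}}
(1)$\Rightarrow$(2). Pull-back by $f$ preserves both absolute continuity and singularity. So the absolutely continuous part of $\mu_f$ satisfies $f^*\mu=d\cdot\mu$, and its density is the required $\rho$.

(2)$\Rightarrow$(3). Take $\psi$ and $\Gamma$ from Propositions~\ref{develop} and~\ref{quotient}. By \eqref{homothety}, $\psi_1(z)=f(\psi(d^{-1/n}z))$ is another developing map. Choose $z_1\notin B_{\psi_1}$ with $\psi_1(z_1)\notin\psi(B_\psi)$. Since $\psi$ is surjective, Lemma~\ref{unique} gives an isometry $\gamma$ with $\psi_1=\psi\circ\gamma$. Thus $f\circ\psi=\psi\circ A$ for $A(z)=\gamma(d^{1/n}z)$. For $\delta\in\Gamma$ we have $\psi A\delta A^{-1}=f\psi A^{-1}=\psi$, so $A\Gamma A^{-1}\subset\Gamma$.

(3)$\Rightarrow$(1). Let $\lambda$ be the image under $\psi$ of normalized Lebesgue measure on a fundamental domain of $\Gamma$. It is equivalent to the volume, say $\vol=w\lambda$. Since $A$ has constant Jacobian, $f^*\lambda$ is a multiple of $\lambda$. Comparing masses gives $f^*\lambda=d\cdot\lambda$, so $\lambda$ is invariant. The measures in \eqref{equil} are then $(w\circ f^k)\lambda$. Their densities have the same distribution with respect to $\lambda$, so they are uniformly integrable. Hence $\mu_f$ is absolutely continuous.\qed

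\section{Rational homology spheres}\label{S4}

In this section $M$ is as in Theorem~\ref{T3}. All manifolds, maps and balls are PL. We use general position and regular neighborhoods as in \cite{RS}. Write $W_N$ for the connected sum of $N$ copies of $S^1\times S^{n-1}$, with $W_0=S^n$.

\subsection{Removing folds}
Call a map from a closed oriented $n$-manifold $W$ to $M$ \emph{nondegenerate} if it is simplicial and injective on each simplex for some triangulations. Each $n$-simplex of $W$ is then \emph{positive} or \emph{negative}, according to whether its orientation is preserved. A nondegenerate map without negative simplices is a branched covering.

Suppose that disjoint $n$-balls $D_+,D_-\subset W$ are mapped homeomorphically onto the same ball, the first positively and the second negatively. To \emph{cancel} them is to remove their interiors and identify boundary points with equal images. This produces a nondegenerate map from a new closed oriented manifold. The operation either forms the connected sum of two components or adds a summand $S^1\times S^{n-1}$ to one component. So it preserves the property that every component is some $W_N$.

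\begin{prop}\label{folds}
For some $N$ there is a branched covering $W_N\to M$.
\end{prop}

\begin{proof}
\emph{A map with a good ball.} By the rational Hurewicz theorem there is a map $S^n\to M$ of positive degree. By general position we may take it nondegenerate. Let $B$ be an $n$-ball in the interior of an $n$-simplex of $M$. Its preimage consists of disjoint balls, with more positive than negative ones. Cancel all the negative ones.

We obtain a nondegenerate map $u:W\to M$, where $W$ is some $W_N$, with two properties. A ball $D\subset W$ is mapped homeomorphically and positively onto $B$. All negative simplices are mapped into $X=M\setminus\Int B$.

Let $T$ be a triangulation of $M$ for which $u$ is simplicial, and let $T_m$ be its edgewise subdivision of order $m$. The mesh of $T_m$ tends to zero. Each $n$-simplex of $T_m$ meets at most $C$ such simplices, itself included, with $C$ independent of $m$.

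\emph{Separating the negative simplices.} Pull $T_m$ back to $W$. For each negative simplex $s$, let $B_s$ be the union of $u(s)$ and a thin exterior collar. Choose the collars so that $B_s\cap B_{s'}=\emptyset$ whenever $u(s)\cap u(s')=\emptyset$.

Change $u$ in the interior of $s$ as follows. Map an interior collar of $\partial s$ homeomorphically onto the exterior collar of $u(s)$. Map the remaining ball $D_s\subset\Int s$ homeomorphically onto $B_s$. The collar has been reflected across $\partial u(s)$, so it is mapped positively, while $D_s$ is mapped negatively.

The resulting map $u_m$ is positive outside the pairwise disjoint balls $D_s$, and it agrees with $u$ on $D$. The number of simplices $s'$ with $B_{s'}\cap B_s\ne\emptyset$ is bounded independently of $s$ and $m$. So we can color the negative simplices with $C_1$ colors, $C_1$ independent of $m$, in such a way that distinct simplices of the same color have disjoint balls $B_s$.

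\emph{Many copies.} Put $k=n+nCC_1$. The manifold $X$ is connected with non-empty boundary, so it is a regular neighborhood of a polyhedron of dimension at most $n-1$. Move $k$ copies of this polyhedron into general position by ambient isotopies. Then any $n+1$ of them have empty intersection. Regular neighborhoods can be shrunk by ambient isotopy. Hence there are orientation preserving homeomorphisms $\phi_1,\dots,\phi_k$ of $M$ such that any $n+1$ of the compact sets $X_i=\phi_i(X)$ have empty intersection. Fix $l$ so large that each simplex of $T_l$ meets at most $n$ of the $X_i$.

Consider the triples $(i,c,Q)$, where $c$ is a color and $Q$ is an $n$-simplex of $T_l$ that meets $X_i$. Say that two distinct triples \emph{conflict} if their simplices intersect. Each triple conflicts with fewer than $nCC_1$ others. For each $Q$ there are at least $k-n=nCC_1$ indices $j$ with $Q\cap X_j=\emptyset$. Treating the triples one at a time, we can therefore choose indices $j(i,c,Q)$ so that
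\[
Q\subset\phi_{j(i,c,Q)}(\Int B)
\]
and conflicting triples receive different indices.

\emph{Cancellation.} Take $k$ disjoint copies of $W$ and map the $i$-th one to $M$ by $\phi_i\circ u_m$. To the ball $D_s$ in the $i$-th copy assign a triple $(i,c,Q)$, where $c$ is the color of $s$ and $Q$ contains a point of $\phi_i(u(s))\subset X_i$. Let $j$ be the index of this triple.

Take $m$ so large and the collars so thin that two things hold. First, each $\phi_i(B_s)$ lies in the corresponding $\phi_j(\Int B)$. Second, if two of the balls $\phi_i(B_s)$ intersect, then their simplices $Q$ intersect. In the latter case their triples are distinct, by the choice of colors. So these triples conflict and have different indices $j$.

Pair $D_s$ in the $i$-th copy with the preimage of $\phi_i(B_s)$ in the ball $D$ of the $j$-th copy. By the preceding paragraph all these positive and negative balls are pairwise disjoint. Cancel every pair. No negative simplices remain, so each component of the resulting manifold is a branched covering of $M$.
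\end{proof}

\subsection{Simple coverings}
Call a branched covering $\pi:W\to M$ \emph{simple} if there are compact polyhedra $\Sigma_0\subset\Sigma\subset M$ such that:
\begin{itemize}
\item $\dim\Sigma_0\le n-3$, and $\Sigma\setminus\Sigma_0$ is a locally flat submanifold of codimension two;
\item $\pi$ is a covering over $M\setminus\Sigma$;
\item the monodromy of a small circle around $\Sigma\setminus\Sigma_0$ is a transposition.
\end{itemize}

\begin{lem}\label{simple}
A branched covering $\pi:W\to M$ can be replaced by a simple one with the same source and degree.
\end{lem}

\begin{proof}
Make $\pi$ simplicial. For an $(n-2)$-simplex $t$ of $M$ or $W$, let $D_t$ be its dual $2$-cell in the barycentric subdivision. The joins $\partial t*D_t$ cover the manifold and have disjoint interiors. If $\pi(t')=t$, then on $\partial t'*D_{t'}$ the map $\pi$ is the join of an isomorphism $\partial t'\to\partial t$ and a map $D_{t'}\to D_t$. The latter is the cone on a covering of circles of some degree $e$.

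Replace this cone by a branched covering of discs with the same boundary values and $e-1$ interior branch points of order two. Choose all critical values in $D_t$ distinct, also for different $t'$. Taking joins gives a branched covering $W\to M$. It is simple: $\Sigma_0$ is the $(n-3)$-skeleton, and $\Sigma$ is the union of $\Sigma_0$ and the cones $\partial t*v$ over the critical values $v$.
\end{proof}

Let $\pi$ be simple. A \emph{matching arc} is an embedded arc $\alpha\subset M$ that meets $\Sigma$ exactly in its two endpoints, both outside $\Sigma_0$, and over which the same two sheets come together at both ends. These two lifts of $\alpha$ form an embedded circle $\ell_\alpha\subset W$.

\begin{lem}\label{matching}
Let $\pi:W\to M$ be simple of degree at least three, with $W$ connected. Then every loop in $W$ is freely homotopic to a suitably oriented $\ell_\alpha$ for some matching arc $\alpha$.
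\end{lem}

\begin{proof}
Let $\widetilde W$ be the universal cover of $W$, with deck group $H$. Let $Y\subset\widetilde W$ be the fiber over a point $y\in M\setminus\Sigma$. The group $H$ acts freely on $Y$, with at least three orbits. The monodromy action of $\Pi=\pi_1(M\setminus\Sigma,y)$ on $Y$ commutes with $H$. It is transitive, since removing a polyhedron of codimension two leaves $\widetilde W$ connected.

A \emph{meridian} is an element of $\Pi$ that follows a path towards a point of $\Sigma\setminus\Sigma_0$, goes once around $\Sigma$, and returns along the path. Meridians form a conjugation invariant set. They generate $\Pi$, because $M$ is simply connected and a disc in general position misses $\Sigma_0$.

For $a,b\in Y$ in different $H$-orbits, let $r_{a,b}$ be the permutation that exchanges $ha$ and $hb$ for each $h\in H$ and fixes all other points. Every meridian acts as some $r_{a,b}$. Join $a$ and $b$ by an edge, written $a\sim b$, if some meridian acts as $r_{a,b}$. This graph on $Y$ is $H$-invariant and connected. It has the property
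\begin{equation}\label{triangle}
a\sim b,\quad b\sim c,\quad Ha\ne Hc\quad\Longrightarrow\quad a\sim c,
\end{equation}
since in this case $r_{b,c}\,r_{a,b}\,r_{b,c}=r_{a,c}$.

We claim that any two points in different orbits are adjacent. Otherwise take a shortest path $a_0,\dots,a_q$ between two such points, with $q\ge2$. By \eqref{triangle} it alternates between two orbits. The graph is connected and there is a third orbit, so some edge leaves these two orbits. By $H$-invariance, $a_0$ or $a_1$ is adjacent to a point $e$ in another orbit. Repeated use of \eqref{triangle} gives $e\sim a_i$ for all $i$, and one more use gives $a_0\sim a_q$. This is a contradiction.

Now fix $a,b$ in different orbits and any $h\in H$. By the claim, there are paths from $y$ to $\Sigma\setminus\Sigma_0$ whose meridians act as $r_{a,b}$ and $r_{ha,b}$. After a small perturbation their union is a matching arc $\alpha$. The lift of $\ell_\alpha$ that starts at $a$ along the first path passes through $b$ and ends at $ha$. So $\ell_\alpha$ represents the conjugacy class of $h$.
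\end{proof}

\subsection{Removing handles}

\begin{lem}\label{surgery}
Let $\alpha$ be a matching arc of a simple covering $\pi:W\to M$. Then there is a simple covering $W'\to M$ of the same degree, where $W'$ is obtained from $W$ by replacing a regular neighborhood $S^1\times D^{n-1}$ of $\ell_\alpha$ by $D^2\times S^{n-2}$.
\end{lem}

\begin{proof}
Regard discs as cubes, and let $\iota$ be the involution of $D^2\times D^{n-1}$ that changes the sign of one coordinate in each factor. It preserves both pieces of the boundary sphere
\[
S^n=(S^1\times D^{n-1})\cup(D^2\times S^{n-2}).
\]
The quotient of the annulus $S^1\times D^1$ by $\iota$ is a disc with two branch points $p,q$. So the quotient of the first piece is the ball $D^2\times D^{n-2}$, with branch set $\{p,q\}\times D^{n-2}$. Since $\iota$ is a rotation, $S^n/\iota$ is a standard sphere. Hence the quotient of the second piece is also a ball.

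Let $V$ be a small regular neighborhood of $\alpha$ in $(M,\Sigma)$. It consists of two unknotted ball pairs around the endpoints, joined by a one-handle that misses $\Sigma$. So $(V,V\cap\Sigma)$ is homeomorphic to $(D^2,\{p,q\})\times D^{n-2}$. Both meridians act by the same transposition. Hence one component of $\pi^{-1}V$ is a regular neighborhood of $\ell_\alpha$, on which $\pi$ is the quotient map $S^1\times D^{n-1}\to V$ described above. The other components are mapped homeomorphically.

Replace this component by $D^2\times S^{n-2}$. The boundary of the ball $(D^2\times S^{n-2})/\iota$ is already identified with $\partial V$. Extend this identification to the balls by coning, and map the new piece to $V$ by the quotient map. The result is a branched covering of the same degree. Its new branch set comes from the fixed set of $\iota$, so the covering is simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
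Proposition~\ref{folds} gives a branched covering $W_N\to M$. If $N=0$ we are done. Otherwise precompose with a connected threefold covering of $W_N$, whose total space is $W_{3N-2}$, and apply Lemma~\ref{simple}. We may thus assume that $W_N\to M$ is simple of degree at least three. It suffices to lower $N$ by one while keeping these properties.

Write $W_N=W_{N-1}\#(S^1\times S^{n-1})$. By Lemma~\ref{matching}, some $\ell_\alpha$ is homotopic to the circle $S^1\times\{\mathrm{pt}\}$ in the last summand. Since $n\ge4$, the two circles are ambient isotopic. Apply Lemma~\ref{surgery}.

The manifold $S^1\times S^{n-1}$ is the double of a regular neighborhood of $S^1\times\{\mathrm{pt}\}$. So, whichever product structure on that neighborhood is used, the surgery turns this summand into $(S^1\times D^{n-1})\cup_{\rm id}(D^2\times S^{n-2})=S^n$. We obtain a simple covering $W_{N-1}\to M$ of the same degree.
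\end{proof}

\section{Proof of Theorem~\ref{T2}}\label{S5}

Necessity is contained in Corollary~\ref{C1}.

Suppose that $M$ is a Euclidean quotient. We recall the standard construction of a Latt\`es map. Let $\Lambda$ be the translation lattice of $\Gamma$, and let $P$ be the group of linear parts, of order $q$. The elements of $\Gamma$ are the maps $z\mapsto pz+t$ with $p\in P$ and $t\in t_p+\Lambda$, where $t_{pp'}\equiv t_p+pt_{p'}$ modulo $\Lambda$. Summing over $p'$ shows that, after the origin is moved to $q^{-1}\sum t_{p'}$, we have $qt_p\in\Lambda$ for all $p$. Then $A(z)=(q+1)z$ satisfies $A\Gamma A^{-1}\subset\Gamma$. An expanding similarity with this property descends through $\psi$ to a uqr map of $M$ \cite{M1,AKP}.

Suppose now that the universal cover $\widetilde M$ is a closed rational homology sphere. There is a non-constant quasiregular map $\pi:S^n\to M$. Indeed, for $n\le3$ the manifold $\widetilde M$ is diffeomorphic to $S^n$, by the classification of surfaces and by Perelman's theorem. For $n\ge4$ apply Theorem~\ref{T3} to a smooth triangulation of $\widetilde M$ and project to $M$. Smooth triangulations are bi-Lipschitz, so PL branched coverings are quasiregular.

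By Alexander's theorem \cite{Al} there is also a PL branched covering $\beta:M\to S^n$. After composing with a branched self-covering of $S^n$, we may assume that its degree is at least two.

The factorization theorem of Martin and Peltonen \cite{MP} states that every non-injective, non-constant quasiregular self-map of $S^n$ has the form $\varphi\circ h$, with $h$ a quasiconformal homeomorphism and $\varphi$ uqr. Write $\beta\circ\pi=\varphi\circ h$ and put
\[
f=\pi\circ h^{-1}\circ\beta:M\to M .
\]
Then $\deg f\ge2$, and $f^k=\pi\circ h^{-1}\circ\varphi^{k-1}\circ\beta$ for all $k\ge1$. So the distortion of $f^k$ is bounded independently of $k$, and $f$ is uqr.\qed

\end{document}
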